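\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sIH}{\mathsf{IH}}
\newcommand{\main}{\mathrm{main}}

\title{Mori fibrations of large length and a relative Barth theorem}
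\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\varphi : X \to Y$ be a Mori fibration of a smooth complex variety of
dimension $n$. We prove that if the length of $\varphi$ exceeds $n/2$, then all
fibers of $\varphi$ are irreducible and have the same dimension. The bound is
sharp, and nothing else is assumed about the general fiber. As an application
we obtain:
\begin{enumerate}
\item[(i)] the equidimensionality of adjunction-theoretic fibrations of any
coindex $\kappa$ over an $m$-dimensional base for $n \geq 2m+2\kappa-1$, and
\item[(ii)] in the case of maximal length, the scroll conjecture of Beltrametti
and Sommese and its extension by H\"oring and Novelli.
\end{enumerate}
The proof moves cohomology classes, with and without supports, along chains of
rational curves by means of the relative hard Lefschetz theorem.
\end{abstract}

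\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
A fiber of a Mori fibration can differ from the general one in two basic ways:
\begin{enumerate}
\item[(i)] its dimension can be larger,
\item[(ii)] it can have several irreducible components.
\end{enumerate}
Both happen even when the total space is smooth. For fibrations in projective
spaces, conjectures of Beltrametti and Sommese \cite{BS} and of H\"oring and
Novelli \cite{HN} predict that (i) does not occur if the base is small compared
to the fiber. In this paper we exclude both (i) and (ii) for arbitrary Mori
fibrations, under a single numerical condition which specializes to the one in
these conjectures.

For a general Fano manifold there is no description of the possible limits of
smooth fibers, so we cannot argue with an explicit model of the family. We use
instead a Barth type theorem for the cohomology of the special fibers.

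\subsection{Mori fibrations}
Let $X$ be a smooth quasi-projective variety. A \emph{Mori fibration} is a
projective surjective morphism with connected fibers
\[ \varphi : X \to Y \]
onto a normal variety, such that $-K_X$ is $\varphi$-ample and
$0<\dim Y<\dim X$. The relative Picard number is arbitrary. We write
\[ n = \dim X, \quad m = \dim Y, \quad r = n-m, \quad h = c_1(X). \]
The \emph{length} of $\varphi$ is
\[ \ell = \min \{ -K_X \cdot C \ | \ C \subset X \text{ a rational curve contracted by } \varphi \}. \]
By Mori's theorem applied to a general fiber we have $\ell \leq r+1$.

\subsection{The scroll conjecture}
Assume that $X$ is projective and that $L$ is an ample line bundle on $X$. We
call $\varphi$ an \emph{adjunction-theoretic fibration of coindex $\kappa$} if
$K_X + (r+1-\kappa) L$ is the pullback of an ample line bundle on $Y$. For
$\kappa=0,1,2,3$ these are the scrolls and the quadric, del Pezzo and Mukai
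fibrations of \cite{BS}. The following conjectures are stated here as in
\cite[Sec.~1]{HN}.

\begin{conj}[{Beltrametti--Sommese, cf.\ \cite[Conj.~14.1.10]{BS}}] \label{conj:BS}
A scroll with $n \geq 2m-1$ is equidimensional.
\end{conj}

\begin{conj}[H\"oring--Novelli] \label{conj:HN}
An elementary Mori fibration of length $\ell = r+1$ with $n \geq 2m-1$ is
equidimensional.
\end{conj}

Conjecture~\ref{conj:BS} was proven for very ample $L$ and $n \geq 2m$ by
Wi\'sniewski \cite{WisNef}, following Ein \cite{Ein}. There are also results
for bases of small dimension, see \cite{BSW, Tironi} and the survey \cite{AW}.
In the setting of Conjecture~\ref{conj:HN} it is shown in \cite{HN} that
$\varphi$ is birational to a projective bundle.

\subsection{Equidimensionality}
If $\ell=r+1$, the condition $n \geq 2m-1$ is equivalent to $2 \ell > n$. Our
main result says that this inequality suffices for every value of the length.

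\begin{thm} \label{thm:main}
Let $\varphi : X \to Y$ be a Mori fibration with $2 \ell > n$, and let $F$ be
any fiber.
\begin{enumerate}
\item[(i)] $F$ is irreducible of dimension $r$.
\item[(ii)] We have $H_j(F,\BQ) \cong H_j(\p^r,\BQ)$ for all $j > 2r - (2\ell-n)$.
\end{enumerate}
\end{thm}

An adjunction-theoretic fibration of coindex $\kappa$ has length at least
$r+1-\kappa$. This gives:

\begin{cor} \label{cor:adjunction}
An adjunction-theoretic fibration of coindex $\kappa$ with
$n \geq 2m+2\kappa-1$ is equidimensional and has irreducible fibers.
\end{cor}

An equidimensional scroll is a projective bundle \cite[Lemma~2.12]{Fujita}, and
so is an equidimensional elementary Mori fibration of length $r+1$
\cite[Thm.~1.3]{HN}. In the extreme case $\ell=r+1$ we therefore find:

\begin{cor}
Conjectures~\ref{conj:BS} and~\ref{conj:HN} hold, and in both cases $\varphi$
is a projective bundle.
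\end{cor}

\begin{example}[Sharpness] \label{ex:sharp}
Let $\ell \geq 2$ and consider the smooth divisor
\[ X = \{ x_0 y_0 + \ldots + x_{\ell} y_{\ell} = 0 \} \subset \p^{\ell} \times \p^{\ell+1} \]
of dimension $n=2\ell$. The projection to $\p^{\ell+1}$ has length $\ell$. Its
general fiber is $\p^{\ell-1}$ and one fiber is $\p^{\ell}$. So the hypothesis
of Theorem~\ref{thm:main} cannot be weakened to $2\ell \geq n$.

For part (ii), take a general divisor of bidegree $(2,1)$ in
$\p^{r+1} \times \p^1$ with $r \geq 3$ odd. The projection to $\p^1$ has
$\ell=r$, and its singular fibers are quadric cones with two-dimensional
homology in degree $r+1 = 2r-(2\ell-n)$.
\end{example}

\begin{example}
For $\ell=r+1$ the hypothesis can also be written as $m \leq \ell$. This form
does not generalize. Let $E=\BC^{2k+1}$ with $k \geq 3$, let
$Y \subset \p(\wedge^2 E^{\vee})$ be a general linear subspace of dimension
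$10$, and let
\[ X = \{ (A,\omega) \in \mathrm{Gr}(k,E) \times Y \ | \ \omega|_A = 0 \}. \]
Then $X$ is smooth and $-K_X$ restricts to $\CO(k+2)$ on the fibers over $Y$,
so $\ell \geq k+2$. The general fiber has dimension $r=k(k+3)/2$. The forms
with $5$-dimensional kernel have codimension $10$, so $Y$ contains one. Its
isotropic subspaces $A$ meeting the kernel in a plane form a family of
dimension $6 + \binom{k-1}{2} + 3(k-2) = r+1$.
\end{example}

\subsection{A relative Barth theorem}
One half of the proof of Theorem~\ref{thm:main} is the following statement
about cohomology in low degree.

\begin{thm} \label{thm:Barth}
Let $\varphi : X \to Y$ be a Mori fibration with $2\ell>n$, let $F$ be a fiber,
and let $w \in H^i(F,\BQ)$ where
\[ i < n + 2\ell - \dim (X \times_Y X). \]
There is a number $\lambda \in \BQ$ such that for every morphism
$g : W \to F$ from a smooth projective variety,
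\[ g^{\ast} w = \begin{cases} \lambda \, g^{\ast} h^{i/2} & \text{if } i \text{ is even,} \\ 0 & \text{if } i \text{ is odd.} \end{cases} \]
\end{thm}

Theorem~\ref{thm:Barth} rules out isolated fibers whose dimension jumps by at
least $m/2$. For smaller jumps we need a counterpart for homology in high
degree (Proposition~\ref{prop:homology}). Both come from the same argument, run
once in ordinary cohomology and once in cohomology with supports in $F$.

The model for these results is Barth's theorem on subvarieties of projective
space \cite{Barth}, which Hartshorne derived from the hard Lefschetz theorem
\cite{Hartshorne}. Here rational curves replace the projective embedding. For
classes of degree $2$ the use of chains of rational curves is classical, see
\cite{WisMukai, BSW, KMM}. The starting point in higher degree is the divided
difference operator of a $\p^1$-bundle, known from Schubert calculus
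\cite{BGG}.

\subsection{Contents}
Section~\ref{sec:IH} contains two consequences of the decomposition theorem. In
Section~\ref{sec:chains} we introduce balanced correspondences, show that they
can be composed, and construct them from chains of rational curves.
Section~\ref{sec:fibers} applies this to the fibers of $\varphi$ and proves
Theorem~\ref{thm:Barth}. The proof of Theorem~\ref{thm:main} is completed in
Section~\ref{sec:proof}.

\subsection{Convention}
Varieties are irreducible and defined over $\BC$. Homology, cohomology and
constructible sheaves have rational coefficients. For a variety $W$ over $Y$
and a subset $A \subset Y$ we let $W_A$ be the preimage of $A$. If $W$ maps to
a product of copies of $X$, then $\gamma_k$ is the pullback to $W$ of a class
$\gamma$ on the $k$-th factor. For a subvariety $Z$ of a fiber of $\varphi$ we
set $\deg Z = \int_Z h^{\dim Z} > 0$.

\section{Intersection cohomology} \label{sec:IH}
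\subsection{The decomposition theorem}
For a variety $W$ let $I_W = \mathrm{IC}_W[-\dim W]$ be the intersection
complex, normalized so that it equals $\BQ_W$ on the smooth locus. There is a
unit morphism $\BQ_W \to I_W$, and it spans
$\mathrm{Hom}(\BQ_W, I_W) = IH^0(W) = \BQ$.

\begin{thm}[{\cite[6.2.5 and 6.2.10]{BBD}, see also \cite{dCM}}] \label{thm:BBD}
Let $g : V \to B$ be a proper morphism of varieties and let $d = \dim V$. Then
\[ Rg_{\ast} I_V \cong \bigoplus_j \CP^j[-j] \]
where the $\CP^j$ are semisimple perverse sheaves. If $\eta$ is the first Chern
class of a $g$-ample line bundle, then
$\eta^t : \CP^{d-t} \to \CP^{d+t}$ is an isomorphism for all $t \geq 0$.
\end{thm}

We also use the defining bounds for a perverse sheaf $\CP$ on $B$. Its
cohomology sheaves vanish in positive degree, and for a closed subset
$\iota : B' \hookrightarrow B$ the cohomology sheaves of $\iota^{!} \CP$ vanish
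in degrees below $-\dim B'$.

\subsection{Negligible classes}
Fix a variety $Y$, a Zariski closed subset $S \subset Y$, and a subset
$U \subset Y$ which is open in the Euclidean topology. For a variety $W$ over
$Y$ and a constructible complex $G$ on $W$ we consider cohomology over $U$ with
supports over $S$:
\[
\sH^i(W,G) = H^i_{W_{S \cap U}}(W_U, G), \quad
\sH^i(W) = \sH^i(W,\BQ_W), \quad \sIH^i(W) = \sH^i(W, I_W).
\]
These groups form graded modules over $H^{\ast}(W_U)$. For a morphism
$g : V \to W$ over $Y$ we have $\sH^i(V,G) = \sH^i(W, Rg_{\ast}G)$. In our
applications $S$ will be $Y$ or a point.

\begin{defn}
A class $\alpha \in \sH^i(W)$ is \emph{negligible} if its image in $\sIH^i(W)$
is zero.
\end{defn}

The next lemma is a form of the functoriality of intersection cohomology
established in \cite{BBFGK, Weber}.

\begin{lemma} \label{lemma:negligible}
Let $g : V \to B$ be a proper surjective morphism of varieties over $Y$, and
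let $\alpha \in \sH^i(B)$.
\begin{enumerate}
\item[(i)] There is a split injection $s : I_B \to Rg_{\ast} I_V$ compatible
with the units.
\item[(ii)] The class $\alpha$ is negligible if and only if $g^{\ast}\alpha$ is.
\item[(iii)] If $\alpha$ is negligible, then so is its restriction to any
closed subvariety of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a dense open subset of $B$ the degree $0$ cohomology sheaf of
$Rg_{\ast} I_V$ is a local system containing the constant sheaf. By
Theorem~\ref{thm:BBD} the complex $I_B$ is hence a direct summand of
$Rg_{\ast}I_V$. The inclusion $s$ induces an injection
$IH^0(B) \to IH^0(V)$ of one-dimensional spaces, so after scaling it takes the
unit to the unit. This shows (i), and (ii) follows.

For (iii) let $g$ be a resolution of singularities. Then $g^{\ast} \alpha = 0$
by (ii). A closed subvariety $B' \subset B$ is the image of a closed subvariety
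$V' \subset V$, and we apply (ii) to $V' \to B'$.
\end{proof}

\subsection{Division by a relatively ample class}
\begin{lemma} \label{lemma:HL}
Let $g : V \to B$ be a projective surjective morphism of varieties over $Y$,
and let $\eta$ be the first Chern class of a $g$-ample line bundle. Let
$\alpha \in \sH^i(B)$ where
\[ i \leq \dim V - \dim B_S + 1. \]
If $g^{\ast} \alpha = \eta \, \xi$ in $\sIH^i(V)$ for some
$\xi \in \sIH^{i-2}(V)$, then $\alpha$ is negligible.
\end{lemma}
\begin{proof}
Let $d = \dim V$ and decompose
\[ Rg_{\ast} I_V = \CM_{-} \oplus \CM_{+}, \quad
\CM_{-} = \bigoplus_{j<d} \CP^j[-j], \quad \CM_{+} = \bigoplus_{j \geq d} \CP^j[-j]. \]
Let $\iota : B_S \hookrightarrow B$ be the inclusion. The complex
$\iota^{!} \CM_{+}$ lies in degrees at least $d - \dim B_S > i-2$. Hence
$\sH^{i-2}(B,\CM_{+}) = 0$, and $\xi$ lies in $\sH^{i-2}(B,\CM_{-})$.

With $s$ as in Lemma~\ref{lemma:negligible}, consider the morphism
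\[ \psi = (s,\eta) : I_B \oplus \CM_{-}[-2] \to Rg_{\ast} I_V. \]
We claim that $\psi$ is injective on perverse cohomology. This holds for $s$,
and by Theorem~\ref{thm:BBD} the map $\eta : \CP^{j} \to \CP^{j+2}$ is
injective for $j<d$. The only perverse cohomology of $I_B$ is the simple object
$\mathrm{IC}_B$ in degree $b = \dim B$. So it remains to see that
$s(\mathrm{IC}_B)$ is not contained in $\eta(\CP^{b-2})$. But $Rg_{\ast}I_V$
has no cohomology sheaves in negative degree, so $\CP^{b-2}$ vanishes on a
dense open subset of $B$, whereas $\mathrm{IC}_B$ does not. This proves the
claim.

The source and target of $\psi$ are direct sums of shifted semisimple perverse
sheaves. Hence there is a morphism $\rho$ in the opposite direction such that
$\rho \circ \psi$ is the identity on perverse cohomology. Then
$\rho \circ \psi$ is an isomorphism, so $\psi$ is injective on $\sH^i(B,-)$. If
$\overline{\alpha} \in \sIH^i(B)$ is the image of $\alpha$, our assumption
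reads $\psi(\overline{\alpha}, -\xi) = 0$. Therefore $\overline{\alpha}=0$.
\end{proof}

\section{Chains of rational curves} \label{sec:chains}
From now on $\varphi : X \to Y$ is a Mori fibration with $2\ell>n$. Both of our
theorems can be checked locally on $Y$, so we assume that $Y$ is affine. Every
complete curve in $X$ is then contracted by $\varphi$. Since $\ell \leq r+1$ we
have
\begin{equation} \label{eq:m} m \leq r+1. \end{equation}

Let $\CX = X \times_Y X$ with its reduced structure. Let $Y^{\circ} \subset Y$
be a smooth dense open subset over which $\varphi$ is smooth, and let
\[ \CX_{\main} \subset \CX \]
be the closure of the preimage of $Y^{\circ}$. It is a variety of dimension
$n+r$.

\subsection{Short curves}
We call a rational curve $C \subset X$ \emph{short} if $-K_X \cdot C \leq n$.
The short curves are parametrized by finitely many components $M$ of the
normalized space of rational curves of $X/Y$, see \cite[II.2]{Kollar}. Each of
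them carries a universal $\p^1$-bundle with an evaluation map,
\[ \pi : \CU \to M, \quad e : \CU \to X. \]
Since $n<2\ell$, a short curve cannot degenerate to a reducible or multiple
cycle. Hence $M$ is proper over $Y$ \cite[II.2.14]{Kollar}. Deformation theory
on $X$ gives $\dim M \geq n+\ell-3$.

By bend and break \cite[Prop.~3.2]{Debarre} only finitely many short curves
pass through two distinct points. So $\CU \times_M \CU \to \CX$ is quasi-finite
away from the diagonal. Its image is a closed subvariety $Q_M \subset \CX$ with
\begin{equation} \label{eq:dimQ} \dim Q_M = \dim M + 2 \geq n+\ell-1. \end{equation}
We let $\CQ \subset \CX$ be the union of all $Q_M$.

\begin{lemma} \label{lemma:connected}
(i) Any two points of a fiber of $\varphi$ are joined by a chain of short
curves.\\
(ii) Two general points of a fiber over $Y^{\circ}$ are joined by a chain of at
most $r$ free short curves.
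\end{lemma}
\begin{proof}
(i) All fibers of a Mori fibration are rationally chain connected \cite{HM}.
Let $g : \p^1 \to X$ be the normalization of a rational curve of degree at
least $n+1$, with $g(0) \neq g(\infty)$. The space $\mathrm{Hom}(\p^1,X)$ has
dimension at least $2n+1$ at $g$. Evaluation at $0$ and $\infty$ maps it to
$\CX$, which has dimension at most $2n-1$. So the deformations of $g$ that fix
both image points have dimension at least $2$, and they stay in one fiber. By
\cite[Prop.~3.2]{Debarre} the two points lie on a connected non-integral cycle
of rational curves of the same total degree. We conclude by induction on the
degree.

(ii) Such a fiber $P$ is a Fano manifold of dimension $r$ and pseudoindex at
least $\ell \geq (r+2)/2$. By \cite{WisMukai, Occhetta} either
$P \cong \p^{r/2} \times \p^{r/2}$ or $P$ has Picard number one. In both cases
two general points are joined by a chain of at most $r$ free rational curves of
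degree at most $r+1$. This is clear in the first case, and in the second it is
\cite{KMM}, see also \cite[IV.4.14]{Kollar}. These curves are short because
$r+1 \leq n$. They are free in $X$ because $P$ has trivial normal bundle.
\end{proof}

\subsection{Balanced correspondences}
Fix $S$ and $U$ as in Section~\ref{sec:IH}, and fix a class
$\gamma \in \sH^i(X)$.

\begin{defn}
A variety $W$ with a proper morphism to $\CX$ is \emph{balanced} (for $\gamma$)
if
\[ \gamma_1 - \gamma_2 = (h_1 - h_2)\, \theta \quad \text{in } \sIH^i(W) \]
for some $\theta \in \sIH^{i-2}(W)$.
\end{defn}

Let $W^{\times} \to W$ be the $\BG_m$-torsor of the line bundle
$K_X^{-1} \boxtimes K_X$, whose first Chern class is $h_1-h_2$. The complex
$I_{W^{\times}}$ is the pullback of $I_W$, so we have the Gysin sequence
\[ \sIH^{i-2}(W) \xrightarrow{\ h_1-h_2\ } \sIH^i(W) \to \sIH^i(W^{\times}). \]
Thus $W$ is balanced if and only if $\gamma_1-\gamma_2$ is negligible on
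$W^{\times}$. Lemma~\ref{lemma:negligible} now gives two rules, which we use
without further comment:
\begin{itemize}
\item $W$ is balanced if and only if its image in $\CX$ is balanced.
\item Closed subvarieties of a balanced variety are balanced.
\end{itemize}

\begin{lemma} \label{lemma:one curve}
Every $Q_M$ is balanced.
\end{lemma}
\begin{proof}
The class $e^{\ast}h$ has positive degree on the fibers of $\pi$, so $1$ and
$e^{\ast}h$ define an isomorphism
$\BQ_M \oplus \BQ_M[-2] \cong R\pi_{\ast} \BQ_{\CU}$. Hence
$e^{\ast}\gamma = \pi^{\ast} \theta_0 + e^{\ast}h \cdot \pi^{\ast}\theta$ for
some $\theta_0, \theta \in \sH^{\ast}(M)$. On $\CU \times_M \CU$ we obtain
$\gamma_1-\gamma_2 = (h_1-h_2) \theta$.
\end{proof}

The key property of balanced correspondences is that they can be composed,
provided that the intermediate point has enough room to move.

\begin{prop}[Composition] \label{prop:composition}
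Let $V \subset X \times_Y X \times_Y X$ be a closed subvariety such that
$p_{12}(V)$ and $p_{23}(V)$ are balanced, and let $B = p_{13}(V)$. If
\[ i \leq \dim V - \dim B_S + 1, \]
then $B$ is balanced.
\end{prop}
\begin{proof}
By assumption there are $\theta, \theta' \in \sIH^{i-2}(V)$ with
\[ \gamma_1 - \gamma_2 = (h_1-h_2) \theta, \quad \gamma_2-\gamma_3 = (h_2-h_3) \theta'. \]
Consider the base change $g : V' = V \times_B B^{\times} \to B^{\times}$ of
$p_{13}$. On $V'$ we have $h_1=h_3$. Adding the two equations therefore gives
\[ \gamma_1 - \gamma_3 = (h_2-h_1)(\theta'-\theta) \quad \text{in } \sIH^i(V'). \]
The left hand side is pulled back from $B^{\times}$. Since $V'$ is closed in
$B^{\times} \times_Y X$, the class $h_2-h_1$ is $g$-ample. Passing to the
torsor raises both $\dim V$ and $\dim B_S$ by one. So Lemma~\ref{lemma:HL}
applies, and $\gamma_1-\gamma_3$ is negligible on $B^{\times}$.
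\end{proof}

\subsection{Classes without supports}
\begin{prop} \label{prop:all chains}
Let $S=Y$ and $i < n+2\ell-\dim \CX$. Then every closed subvariety of $\CX$ is
balanced.
\end{prop}
\begin{proof}
Let $R_0$ be the diagonal and define inductively the closed sets
\[ \CV_k = \{ (x_1,x_2,x_3) \ | \ (x_1,x_2) \in R_k, \ (x_2,x_3) \in \CQ \}, \quad R_{k+1} = p_{13}(\CV_k). \]
Thus $R_k$ consists of the pairs joined by a chain of $k$ short curves, and
$R_1 = \CQ$. By Lemma~\ref{lemma:connected}(i) the $R_k$ cover $\CX$. Since
$\BC$ is uncountable, every closed subvariety of $\CX$ lies in one of them. We
show by induction on $k \geq 1$ that all components of $R_k$ are balanced. The
case $k=1$ is Lemma~\ref{lemma:one curve}.

We first bound the fibers of $p_{13}$. Because $X$ is smooth,
$\CV_1 = \CQ \times_X \CQ$ is locally cut out in $\CQ \times \CQ$ by $n$
equations. By \eqref{eq:dimQ} it has dimension at least $n+2\ell-2$ at every
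point. Hence at every point the fiber of $p_{13} : \CV_1 \to \CX$ has dimension
at least
\[ n+2\ell-2-\dim \CX \geq i-1. \]
The same bound holds on $\CV_k$ for all $k \geq 1$. Indeed, given
$(x_1,x_2,x_3) \in \CV_k$, choose $x$ with $(x_1,x) \in R_{k-1}$ and
$(x,x_2) \in \CQ$. Viewed as subsets of $X$, the fiber of $\CV_1$ over
$(x,x_3)$ contains $x_2$ and is contained in the fiber of $\CV_k$ over
$(x_1,x_3)$.

Now let $B$ be a component of $R_{k+1}$. It is the image of a component $V$ of
$\CV_k$. A general point of $V$ lies on no other component, so the bound gives
$\dim V - \dim B \geq i-1$. The varieties $p_{12}(V) \subset R_k$ and
$p_{23}(V) \subset \CQ$ are balanced by induction. By
Proposition~\ref{prop:composition}, so is $B$.
\end{proof}

\subsection{Classes supported on a fiber}
For a class with supports we can allow a different range of degrees, at the
price of reaching only the main component.

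\begin{prop} \label{prop:free chains}
Let $S=\{ y \}$, let $f = \dim \varphi^{-1}(y)$, and let $i < n+2\ell-2f$. Then
$\CX_{\main}$ is balanced.
\end{prop}
\begin{proof}
Let $M^{\circ}$ be the space of all free short curves, with universal curve
$\CU^{\circ}$. The evaluation map $\CU^{\circ} \to X$ is smooth of relative
dimension at least $\ell-2$. Define the spaces of chains of free short curves
by
\[ \CD_0 = X, \quad \CD_{k+1} = \CD_k \times_X (\CU^{\circ} \times_{M^{\circ}} \CU^{\circ}). \]
A point of $\CD_k$ determines points $x_0, \ldots, x_k \in X$, where
$x_{t-1}$ and $x_t$ lie on the $t$-th curve. For a component $D$ of $\CD_k$ let
$B(D) \subset \CX$ be the closure of its image under $(x_0,x_k)$. We show by
induction on $k \geq 1$ that
\[ B(D) \text{ is balanced and } \dim B(D) \geq n+\ell-1. \]
For $k=1$ the variety $B(D)$ is one of the $Q_M$.

Let $D'$ be a component of $\CD_{k+1}$. Since $\CD_{k+1} \to \CD_k$ is smooth,
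$D'$ dominates a component $D$ of $\CD_k$. Let $V$ be the closure of the image
of $D'$ under $(x_0,x_k,x_{k+1})$. Then
\[ p_{12}(V) = B(D), \quad p_{23}(V) \subset \CQ, \quad p_{13}(V) = B(D'). \]
Moving $x_{k+1}$ along the last curve until it equals $x_k$ shows that $B(D')$
contains $B(D)$. This gives the bound on its dimension.

The non-empty fibers of $D' \to D$ have dimension at least $\ell-1$. On each of
them the map $x_{k+1}$ is generically finite, since only finitely many short
curves pass through two distinct points. Hence
\[ \dim V \geq \dim B(D) + \ell-1 \geq n+2\ell-2. \]
On the other hand $B(D')_S$ lies in $\varphi^{-1}(y) \times \varphi^{-1}(y)$.
It follows that
\[ \dim V - \dim B(D')_S + 1 \geq n+2\ell-1-2f \geq i, \]
so $B(D')$ is balanced by Proposition~\ref{prop:composition}. This completes
the induction.

By Lemma~\ref{lemma:connected}(ii) the finitely many $B(D)$ with
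$1 \leq k \leq r$ cover $\CX_{\main}$. One of them must contain it.
\end{proof}

\section{Cohomology of the fibers} \label{sec:fibers}
Fix a fiber $F = \varphi^{-1}(y)$ and let $f=\dim F$. By constructibility and
proper base change we can choose a Euclidean open neighborhood $U$ of $y$ such
that restriction is an isomorphism
\[ H^{\ast}(X_U) \cong H^{\ast}(F). \]
We identify these rings. A class in $H^{\ast}(X_U)$ is called \emph{vertical}
if it restricts to zero on all fibers over $U \cap Y^{\circ}$. The letter $P$
will denote such a fiber.

Since $h^{f+1} = 0$ on $X_U$, the class
\[ \Sigma = \sum_{t=0}^{f} h_1^t h_2^{f-t} \in H^{2f}(\CX_U) \]
satisfies $(h_1-h_2) \Sigma = 0$. So on any smooth variety $W$ which is
balanced for $\gamma$ we have
\begin{equation} \label{eq:Sigma} \gamma_1 \Sigma = \gamma_2 \Sigma \quad \text{in } \sH^{\ast}(W). \end{equation}

\subsection{Cohomology in low degree}
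\begin{proof}[Proof of Theorem~\ref{thm:Barth}]
Take $S=Y$ and $\gamma=w$. Let $Z \subset F$ be a component of dimension $f$
and let $\widetilde{Z} \to Z$ be a resolution. By
Proposition~\ref{prop:all chains} the smooth variety $W \times \widetilde{Z}$
is balanced. We push \eqref{eq:Sigma} forward to $W$. The left hand side yields
$\deg Z \cdot g^{\ast} w$. The right hand side yields $0$ if $i$ is odd, and
\[ \Big( \int_Z w \, h^{f-i/2} \Big) \, g^{\ast} h^{i/2} \]
if $i$ is even. The coefficient does not depend on $W$.
\end{proof}

\begin{cor} \label{cor:vertical}
Let $w \in H^i(F)$ be vertical, where $i < n+2\ell-\dim \CX$ and $i \leq 2r$.
Then $\int_Z w u = 0$ for all closed subvarieties $Z \subset F$ and all
$u \in H^{\ast}(F)$.
\end{cor}
\begin{proof}
We apply Theorem~\ref{thm:Barth} to a resolution of $Z$. It suffices to show
that $\lambda = 0$ when $i$ is even. Take the flat limit of the smooth fibers
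along a smooth curve mapping to $Y$ whose image contains $y$ and meets
$Y^{\circ}$. This gives an $r$-cycle $\sum_t a_t [Z_t]$ on $F$ which is
homologous in $X_U$ to a fiber $P$. Theorem~\ref{thm:Barth} for resolutions of
the $Z_t$ shows that
\[ 0 = \int_P w \, h^{r-i/2} = \lambda \sum_t a_t \deg Z_t = \lambda \deg P. \qedhere \]
\end{proof}

\begin{example}
The range of degrees can be seen in a fibration with $2\ell=n$. Let $X$ be the
total space of the tautological subbundle $\mathcal{S}$ on
$\mathrm{Gr}(2,\ell+1)$, where $\ell \geq 3$, and let $Y=\BC^{\ell+1}$. The
general fiber is $\p^{\ell-1}$ and the fiber over the origin is the
Grassmannian. The class $c_2(\mathcal{S})$ is vertical and non-zero. Its degree
is $4 = n+2\ell-\dim \CX$.
\end{example}

\subsection{Homology in high degree}
\begin{prop} \label{prop:homology}
Let $\sigma \in H_j(F)$ where $j > 2f-(2\ell-n)$. Assume that either
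\begin{enumerate}
\item[(a)] $f=r$, or
\item[(b)] $\dim \CX = n+r > 2f$, and $\sigma$ is the class of an
$f$-dimensional component of $F$.
\end{enumerate}
Then for all $u \in H^{j-2(f-r)}(F)$ we have
\[ \deg P \cdot \langle \sigma, u \, h^{f-r} \rangle = \langle \sigma, h^{j/2} \rangle \int_P u \, h^{f-j/2}, \]
where the right hand side is zero if $j$ is odd.
\end{prop}
\begin{proof}
Take $S=\{ y \}$. Since $X_U$ is an oriented manifold, $\sigma$ is dual to a
class
\[ \gamma \in H^{2n-j}_F(X_U) = \sH^{2n-j}(X), \]
so that $\langle \sigma, v \rangle = \int_{X_U} \gamma v$ for all
$v \in H^{\ast}(F)$. Let $W \to \CX_{\main}$ be a resolution which is an
isomorphism over $Y^{\circ}$, and let $q_1, q_2 : W \to X$ be the projections.
They are proper. We have $2n-j<n+2\ell-2f$, so $W$ is balanced by
Proposition~\ref{prop:free chains}.

Consider the operators
\[ T = q_{1 \ast} q_2^{\ast}, \quad T' = q_{2 \ast} q_1^{\ast} \ : \ H^k(X_U) \to H^{k-2r}(X_U). \]
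Both sides of \eqref{eq:Sigma} are supported on the compact set $W_S$. We
multiply them by $u_1$ and integrate over $W_U$. By the projection formula the
result is
\begin{equation} \label{eq:T}
\sum_{t=0}^{f} \big\langle \sigma, \, u \, h^t \, T(h^{f-t}) \big\rangle
= \sum_{t=0}^{f} \big\langle \sigma, \, T'(u \, h^t) \, h^{f-t} \big\rangle.
\end{equation}

Let $v \in H^k(X_U)$. Over $Y^{\circ}$ the map $q_1$ is a base change of
$\varphi$, so there $T(v)$ agrees with $\varphi^{\ast} \varphi_{\ast} v$. We
find:
\begin{itemize}
\item If $k<2r$ or $k>2f$, then $T(v)=0$ for degree reasons.
\item If $k=2r$, then $T(v) = \int_P v$ in $H^0(X_U)=\BQ$.
\item If $2r<k \leq 2f$, then $T(v)$ is vertical.
\end{itemize}
The same statements hold for $T'$. The last case does not occur under (a).
Under (b) the degree of $T(v)$ is at most $2f-2r<m$. Moreover
$m < 2\ell-r = n+2\ell-\dim \CX$, and $m \leq 2r$ by \eqref{eq:m}. Hence
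Corollary~\ref{cor:vertical} applies, and these classes do not contribute to
\eqref{eq:T}.

What remains is the term $t=f-r$ on the left and, if $j$ is even, the term
$t=f-j/2$ on the right. This is the claimed identity.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}} \label{sec:proof}
\subsection{Strategy}
Assume that $\varphi$ has a fiber of dimension greater than $r$. The first
three steps lead to a contradiction, and the last one finishes the proof:
\begin{enumerate}
\item We reduce to the case where there is exactly one such fiber.
\item We find a vertical class of small degree which is numerically non-trivial
on a largest component of this fiber.
\item We show by Section~\ref{sec:fibers} that no such class exists.
\item We compute the homology of the fibers in high degree.
\end{enumerate}

\subsection{Step 1: Reduction to an isolated jump}
Let $J \subset Y$ be the closed set of points whose fiber has dimension greater
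than $r$. Since $X$ is irreducible, $\dim J \leq m-2$. Intersect the affine
variety $Y$ with $\dim J$ general hyperplanes. The intersection meets $J$ in a
finite non-empty set. By Bertini's theorem it is normal and its preimage in $X$
is smooth, with canonical bundle the restriction of $K_X$.

Replace $Y$ by a component of this intersection which meets $J$, and $X$ by its
preimage. This does not change $r$, does not increase $n$, and does not
decrease $\ell$. After shrinking $Y$ we may therefore assume that
$J=\{ y \}$. Let $F$, $f$ and $U$ be as in Section~\ref{sec:fibers}. We have
$f>r$ and
\begin{equation} \label{eq:dimX} \dim \CX = \max(n+r, 2f). \end{equation}
Fix a component $Z \subset F$ of dimension $f$.

\subsection{Step 2: Construction of a vertical class}
\begin{prop} \label{prop:vertical class}
There is a vertical class $w \in H^{2k}(F)$ with $k \leq n-f$ such that
\[ \int_Z w \, h^{f-k} \neq 0. \]
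\end{prop}
\begin{proof}
Apply Theorem~\ref{thm:BBD} to $\varphi$, and let
$s_j : \CP^j[-j] \to R\varphi_{\ast}\BQ_X$ be the inclusions of the summands.
The morphisms $s_j$ for $j \leq n$ together with
\[ h^t \circ s_{n-t} : \CP^{n-t}[-n-t] \to R\varphi_{\ast} \BQ_X, \quad t>0, \]
induce an isomorphism on perverse cohomology. So they define another direct sum
decomposition of $R\varphi_{\ast} \BQ_X$. By our choice of $U$, the cohomology
of each summand over $U$ equals that of its stalk at $y$. In particular
$H^q(U,\CP^j) = 0$ for $q>0$.

We have $2f \geq 2r+2 \geq 2\ell > n$. Hence the summands with $j \leq n$ do
not contribute to $H^{2f}(F)$, and
\[ H^{2f}(F) = \bigoplus_{t \geq 2f-n} h^t \cdot s_{n-t}\big( H^{2f-n-t}(U, \CP^{n-t}) \big). \]
The functional $\int_Z$ is non-zero, so it is non-zero on one of these
summands. This gives $t \geq 2f-n$ and $\epsilon \in H^{2f-n-t}(U,\CP^{n-t})$
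such that
\[ w = s_{n-t}(\epsilon) \in H^{2f-2t}(F) \]
satisfies $\int_Z w h^t \neq 0$. With $k=f-t$ we have $0 \leq k \leq n-f$.

It remains to see that $w$ is vertical. Over $Y^{\circ}$ the complex
$\CP^{n-t}$ is a local system placed in degree $-m$. But $\epsilon$ has degree
\[ 2f-n-t = f-n+k > r-n = -m. \]
So $\epsilon$ restricts to zero at every point of $U \cap Y^{\circ}$, and $w$
restricts to zero on the fiber over that point.
\end{proof}

\subsection{Step 3: Equidimensionality}
Let $w \in H^{2k}(F)$ be the class of Proposition~\ref{prop:vertical class}. By
\eqref{eq:m} we have
\[ k \leq n-f \leq m-1 \leq r. \]
We distinguish the two cases in \eqref{eq:dimX}.

\vspace{5pt}
\noindent \textbf{Large jumps: $2f \geq n+r$.}
Here $\dim \CX = 2f$, and hence
\[ 2k \leq 2n-2f < n+2\ell-\dim \CX. \]
Corollary~\ref{cor:vertical} gives $\int_Z w h^{f-k}=0$.

\vspace{5pt}
\noindent \textbf{Small jumps: $2f<n+r$.}
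Here $\dim \CX=n+r$. We apply Proposition~\ref{prop:homology}(b) with
$\sigma=[Z]$, $j=2f$ and $u = w h^{r-k}$. Since $w$ is vertical, we obtain
\[ \deg P \int_Z w \, h^{f-k} = \deg Z \int_P w \, h^{r-k} = 0. \]

Both conclusions contradict Proposition~\ref{prop:vertical class}. Therefore
all fibers of $\varphi$ have dimension $r$.

\subsection{Step 4: Homology of the fibers and conclusion}
We return to the original fibration and let $F$ be any fiber. By Step 3 we have
$f=r$. Let $2r-(2\ell-n)<j \leq 2r$, and note that this forces $j \geq 0$. By
Proposition~\ref{prop:homology}(a) the group $H_j(F)$ vanishes if $j$ is odd.
If $j$ is even, the same proposition shows that
\[ H_j(F) \to \BQ, \quad \sigma \mapsto \langle \sigma, h^{j/2} \rangle \]
is injective. It is non-zero because $h$ is ample on $F$. For $j>2r$ both
groups in the theorem vanish. This proves part (ii).

Finally, every component of $F$ has dimension at least $r$, hence exactly $r$.
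The classes of the components form a basis of $H_{2r}(F)$, and this space is
one-dimensional by part (ii). So $F$ is irreducible, which proves part (i).
\qed

\end{document}
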